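\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{plain}
\newtheorem*{main}{Main Theorem}
\newtheorem*{coroA}{Corollary A}
\newtheorem*{theoremsn}{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\title{Extensive chaos in lattices of standard maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the infinite chain of standard maps joined by harmonic springs, that is, the discrete sine-Gordon equation, has Kolmogorov--Sinai entropy per site between $\log(K/2)$ and $\log(K/2)+2/K$. This deterministic Hamiltonian system is therefore extensively chaotic for every $K>2$. The lower bound extends to lattices of any dimension and to chains of Froeschl\'e maps. It also holds for the Lyapunov exponents of finite chains of any length, if one end is kicked at random.

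The proof has two parts. The first is a subharmonicity argument along the light rays of the lattice. The second is Pesin's entropy formula in the thermodynamic limit, which we establish for every $\mathcal C^2$ lattice of standard-type maps with finite range, with no hyperbolicity assumption.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

How fast a conservative diffeomorphism $f$ separates nearby orbits is recorded by the singular values $\sigma_1\geq\sigma_2\geq\cdots$ of the derivatives of its iterates.

\begin{definition}
The \emph{exponents at time $T$} of $f$ at the point $z$ are the numbers $\frac1T\log\sigma_i(d_zf^T)$. Their limits as $T\to\infty$ are the \emph{Lyapunov exponents} at $z$.
\end{definition}

On a compact manifold these limits exist almost everywhere. If $f$ is $\mathcal C^2$, Pesin's formula \cite{Pesin} identifies the entropy of volume with the mean sum of the positive ones. The classical test for lower bounds on this sum is the standard family
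\begin{equation}\label{eq.standard}
s_K(x,y)=(2x-y+K\sin x,\ x),\qquad (x,y)\in\T^2,\quad \T=\R/2\pi\Z .
\end{equation}
Chirikov \cite{Chirikov} predicted that its entropy is close to $\log(K/2)$ for large $K$, and Sinai \cite{SinaiBook} conjectured that it is positive. The difficulty is that the expansion gained away from $\{\cos x=0\}$ can be undone near this set. In fact there are elliptic islands for a residual set of large parameters \cite{Duarte}.

For a long time lower bounds were available only for driven versions of \eqref{eq.standard}. Berger and Carrasco \cite{BC} drove one map by a fast Anosov diffeomorphism. Carrasco \cite{Carrasco} did the same for products of standard maps and for weakly coupled Froeschl\'e maps; see \cite{COSY} for recent developments. Independent noise was used by Blumenthal, Xue and Young \cite{BXY} for one map, and by Blumenthal, Xue and Yang \cite{BXYang} for several coupled maps. Two recent preprints treat the undriven map.

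\begin{theoremsn}[OpenAI \cite{OpenAI}, Slijep\v{c}evi\'c \cite{Sli}]
The entropy of $s_K$ with respect to area is positive for all sufficiently large $K$. It equals $\log K+O(1)$ for $K\geq2\pi\exp(2^{50000})$.
\end{theoremsn}

In all these works the number of maps is fixed first, and $K$ is then taken large. Coupled standard maps, however, serve as models of Hamiltonian systems with many degrees of freedom. There one expects chaos to be \emph{extensive}: at a fixed $K$, the entropy and the number of positive exponents should be proportional to the number of sites \cite{Ruelle82,LPR,KK,Sinai96}. The rigorous results of this kind that we know for deterministic systems concern weakly coupled uniformly hyperbolic maps \cite{BS,PS,Jiang}, linear systems \cite{LSW} and gases of hard spheres \cite{SC}. None of them applies to standard maps.

We prove extensivity for the simplest such chain. Put a standard map at each $x\in\Z$ and join neighbors by a unit spring:
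\begin{equation}\label{eq.sg}
q_x(t+1)-2q_x(t)+q_x(t-1)=q_{x+1}(t)-2q_x(t)+q_{x-1}(t)+K\sin q_x(t),\qquad q_x(t)\in\T .
\end{equation}
This is also the central difference scheme for the sine-Gordon equation. It defines a map $F$ of $\T^{\Z}\times\T^{\Z}$ that preserves the product of Lebesgue measures. The solutions that do not depend on $x$ are the orbits of $s_K$, so the chain contains all the non-hyperbolic behavior of the standard map.

The entropy of $F$ alone is infinite even for $K=0$, because information flows in from infinity. The meaningful quantity is the \emph{entropy per site} $h$, which is the entropy of the $\Z^2$-action generated by $F$ and the spatial shift. It vanishes for $K=0$.

\begin{theorem}\label{thm.sg}
For every $K>0$ the entropy per site of the chain \eqref{eq.sg} satisfies
\[
\log\frac K2\ \leq\ h\ \leq\ \log\frac K2+\frac2K .
\]
It equals the sum per site of the positive Lyapunov exponents of the infinite chain. Moreover, fix $T\geq1$ and $R>0$, and close the chain into a ring of $L$ sites. Among the $L$ largest exponents at time $T$, the mean proportion of those not exceeding $\log R$ is at most $3(R+2)/K+o(1)$ as $L\to\infty$.
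\end{theorem}

Thus Chirikov's value is a true lower bound at every parameter, and it is asymptotically exact. The same method gives a result on random products, in which a one-dimensional noise controls arbitrarily many maps.

\begin{theorem}\label{thm.noise}
Consider \eqref{eq.sg} on the sites $1,\dots,N$, with $q_0(t)=0$ and with $q_{N+1}(t)$ independent and uniformly distributed. For all $K>0$ and $N\geq1$, for Lebesgue almost every initial condition and almost surely, the Lyapunov exponents satisfy
\[
\chi_1+\dots+\chi_N\geq N\log\frac K2 .
\]
If $K>9N$ the system is non-uniformly hyperbolic, with $\chi_N\geq\log\big(\frac K{3N}-2\big)$.
\end{theorem}

The method is unrelated to that of \cite{OpenAI,Sli}. We express the sum of the exponents through the determinant of the linearized equation on a large region of space-time, as in the Thouless formula. Once everything on one side of a light ray $\{x+t=k\}$ is known, the solution on the ray is determined up to a common phase, and this phase is uniformly distributed. The determinant is a trigonometric polynomial in the phase, so Herman's subharmonicity argument \cite{Herman} applies, one ray at a time.

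Knill \cite{Knill} proposed to use subharmonicity for $s_K$ itself. The obstacle there is that the iterates are exponentials of exponentials, and working ray by ray avoids it. The freedom along light rays is familiar from permutive cellular automata and from lattices with space-time duality, where it is used to prove mixing \cite{Sher,GO,Laksh}.

To pass from determinants to entropy we need a version of Pesin's formula whose errors are uniform in the dimension. Its proof takes up the last section.

\section{Statement of the Main Result}

\subsection{Lattices of standard-type maps}
Fix $d,m\geq1$ and let $X=(\T^m)^{\Z^d}$. A configuration $q\in X$ has coordinates $q_x^i$, with $x\in\Z^d$ and $1\leq i\leq m$.

\begin{definition}
A map $\Phi:X\to X$ is \emph{local}, with range $r\geq1$, if it commutes with the translations of $\Z^d$ and $\Phi(q)_0$ is a $\mathcal C^2$ function of $(q_y)_{|y|_\infty\leq r}$.
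\end{definition}

A local map defines a homeomorphism $F(q,q')=(\Phi(q)-q',\,q)$ of $X\times X$. It preserves the Haar measure $\mu$ and commutes with translations. Writing $F^t(z)=(q(t),q(t-1))$, we have
\begin{equation}\label{eq.field}
q_x(t+1)+q_x(t-1)-\Phi(q(t))_x=0,\qquad (x,t)\in\Z^{d+1}.
\end{equation}
When $z$ has law $\mu$, this is a stationary random field on $\Z^{d+1}$. We write $\E$ and $\Prob$ for mean and probability, $\norm{\cdot}$ for the Euclidean norm, and $a^+=\max(a,0)$.

\subsection{Entropy and exponents per site}
A sequence of finite sets $\Lambda_j\subset\Z^{d+1}$ is \emph{F\o lner} if $|\Lambda_j\triangle(\Lambda_j+v)|=o(|\Lambda_j|)$ for every $v$. For a finite partition $\xi$ of $X\times X$, let $\xi^\Lambda$ be the join of its translates by the elements of $\Lambda$, and let $\Ent$ denote Shannon entropy. The quotient $\Ent(\xi^\Lambda)/|\Lambda|$ has the same limit $h(\xi)$ along all F\o lner sequences, and this limit is its infimum over boxes.

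\begin{definition}
The \emph{entropy per site} of $F$ is $h=\sup_\xi h(\xi)$.
\end{definition}

We use two more standard facts \cite[Chapter 9]{KL}. First, $h=\lim h(\xi_j)$ for every increasing sequence of partitions whose translates together generate the $\sigma$-algebra. Second, the restriction of the action to a subgroup of index $T$ has entropy $Th$.

For $L>2r$, let $F_L$ be the restriction of $F$ to the configurations of period $L$ in each direction. It is a diffeomorphism of a torus of dimension $2mL^d$, and we equip this torus with its invariant Lebesgue measure. Let $\chi_i(L,T)$ be the exponents of $F_L$ at time $T$, and put
\begin{equation}\label{eq.Sigma}
\Sigma_T=\lim_{L\to\infty}\frac1{L^d}\,\E\sum_i\chi_i(L,T)^+ .
\end{equation}
The \emph{sum per site of the positive Lyapunov exponents} of $F$ is $\lim_{T\to\infty}\Sigma_T$. The existence of these limits is part of the Main Theorem.

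\subsection{Harmonically coupled families}
Let $e$ be the first basis vector of $\Z^d$. For $\theta\in\T$, let $q+\theta$ be the configuration obtained by adding $\theta$ to every coordinate of $q$. Consider local maps of the form
\begin{equation}\label{eq.Phi}
\Phi(q)_x^i=K_i\sin q_x^i+c\,(q_{x+e}^i+q_{x-e}^i)+\Psi(q)_x^i ,
\end{equation}
where the $K_i$ are non-zero real numbers and $c$ is a non-zero integer.

\begin{definition}
The map \eqref{eq.Phi} is \emph{harmonically coupled} if the local map $\Psi$ satisfies:
\begin{enumerate}
\item[\textbf{C-1}] $\Psi(q)_x$ depends only on the $q_y$ with $y_1=x_1$.
\item[\textbf{C-2}] $d_{q+\theta}\Psi=d_q\Psi$ for all $q$ and $\theta$.
\end{enumerate}
\end{definition}

No smallness is required of $\Psi$. For such a map we set
\[
\kappa=\sum_{i=1}^m\log\frac{|K_i|}2,\qquad K=\min_i|K_i|,\qquad
\rho^2=2+2c^2+\sup_{q,i}\sum_{y,j}\Big|\frac{\partial\Psi(q)^i_0}{\partial q_y^j}\Big|^2 .
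\]

\begin{main}
\begin{enumerate}
\item[(a)] For every local map $\Phi$ the limits \eqref{eq.Sigma} exist, and
\[
h=\lim_{T\to\infty}\Sigma_T=\inf_T\Sigma_T .
\]
\item[(b)] If $\Phi$ is harmonically coupled, then
\[
\kappa\leq h\leq\kappa+\frac{m\rho}K .
\]
\end{enumerate}
\end{main}

\begin{remark}\label{rem.scope}
Part (a) covers all finite range couplings, including those made only of sines of differences \cite{KK}. Part (b) needs a harmonic spring of integer stiffness in one direction.

In \eqref{eq.Sigma} the size goes to infinity before the time does. We claim nothing about the Lyapunov exponents of an undriven finite ring, and in particular we do not recover \cite{OpenAI,Sli}. For the chain \eqref{eq.sg} we leave open whether $h>0$ for $0<K\leq2$, and whether the proportion of zero exponents is exactly zero.
\end{remark}

Section~\ref{sec.app} contains applications and examples. In Section~\ref{sec.rays} we define a mean determinant $\gamma$ and prove the bounds of part (b) for it. In Section~\ref{sec.entropy} we show that $h=\gamma=\lim\Sigma_T$.

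\section{Applications and examples}\label{sec.app}

\subsection{The Lyapunov spectrum}
The lower bound for the sum of the exponents is so close to the obvious upper bound that it controls most of them individually. The next two lemmas are independent of the Main Theorem.

\begin{lemma}\label{lem.row}
Let $\Phi$ be harmonically coupled, and let $W_\alpha(q)$ be the row of $d_q\Phi$ with index $\alpha=(x,i)$. For all $q$ and $R\geq0$,
\[
\int_\T\frac12\log\big(\norm{W_\alpha(q+\theta)}^2+2+R^2\big)\,\frac{d\theta}{2\pi}\leq\log\frac{|K_i|}2+\frac{\rho+R}{|K_i|}.
\]
\end{lemma}

\begin{proof}
By \textbf{C-2}, the integrand equals $\log|K_i\cos(q_x^i+\theta)-w|$ for a complex number $w$ that does not depend on $\theta$, with $|w|^2\leq\rho^2+R^2$. Write $w=K_i(u+u^{-1})/2$ with $|u|\geq1$. By Jensen's formula the integral is $\log(|K_i|/2)+\log|u|$. Finally, $|w|\geq|K_i|\sinh(\log|u|)\geq|K_i|\log|u|$.
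\end{proof}

For $R>0$ put $\phi_R(\chi)=\frac12\log(e^{2\chi}+R^2)$. This function is convex and increasing. The difference $\phi_R(\chi)-\chi$ is positive, and it exceeds $\frac13$ when $\chi\leq\log R$. Hence, for any real numbers $\chi_i$,
\begin{equation}\label{eq.count}
\#\{i:\chi_i\leq\log R\}\leq3\sum_i\big(\phi_R(\chi_i)-\chi_i\big).
\end{equation}

\begin{lemma}\label{lem.horn}
Let $W_1,\dots,W_T$ be symmetric $n\times n$ matrices with rows $W_{t,\alpha}$. Put $M_t=\left(\begin{smallmatrix}W_t&-I\\ I&0\end{smallmatrix}\right)$ and $\chi_i=\frac1T\log\sigma_i(M_T\cdots M_1)$. Then $\chi_n\geq0\geq\chi_{n+1}$, and
\[
\sum_{i=1}^n\phi_R(\chi_i)\leq\frac1T\sum_{t=1}^T\sum_\alpha\frac12\log\big(\norm{W_{t,\alpha}}^2+2+R^2\big).
\]
\end{lemma}

\begin{proof}
The first claim holds because the $M_t$ are symplectic. Diagonalizing $W_t$ splits $M_t$ orthogonally into blocks $\left(\begin{smallmatrix}w&-1\\1&0\end{smallmatrix}\right)$, whose singular values $\sigma^{\pm1}$ satisfy $\sigma^2+\sigma^{-2}=w^2+2$. Therefore
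\[
\sum_{i\leq n}\phi_R(\log\sigma_i(M_t))\leq\tfrac12\log\det(W_t^2+2+R^2)\leq\sum_\alpha\tfrac12\log\big(\norm{W_{t,\alpha}}^2+2+R^2\big),
\]
the last step being Hadamard's inequality. The product of the $k$ largest singular values is submultiplicative. So $(\chi_i)_{i\leq n}$ is weakly majorized by the average over $t$ of the vectors $(\log\sigma_i(M_t))_{i\leq n}$. Since $\phi_R$ is convex and increasing, the lemma follows; see \cite[Chapter II]{Bhatia}.
\end{proof}

\begin{coroA}
Let $\Phi$ be harmonically coupled, with symmetric derivative. For all $T\geq1$ and $R>0$, with $n=mL^d$,
\[
\limsup_{L\to\infty}\ \frac1n\,\E\,\#\{i\leq n:\chi_i(L,T)\leq\log R\}\leq\frac{3(\rho+R)}K .
\]
\end{coroA}

\begin{proof}
At each time, the configuration of $F_L$ is uniformly distributed. Lemmas~\ref{lem.row} and~\ref{lem.horn} give $\E\sum_{i\leq n}\phi_R(\chi_i)\leq L^d\kappa+n(\rho+R)/K$. By the Main Theorem, $L^{-d}\,\E\sum_{i\leq n}\chi_i\to\Sigma_T\geq\kappa$. Now apply \eqref{eq.count}.
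\end{proof}

\subsection{Examples: coupled standard maps}

\subsubsection{The sine-Gordon chain}
Equation \eqref{eq.sg} is the case $d=m=c=1$, $\Psi=0$, for which $\rho=2$. Theorem~\ref{thm.sg} follows from the Main Theorem and Corollary A.

For $K=0$, the Fourier transform shows that $\norm{dF_L^T}=O(T)$ uniformly in $L$, so $h=0$ by part (a). For $K\in2\pi\Z$, the constant configuration $\pi/2$ is a fixed point with the same linearization as for $K=0$. Uniform hyperbolicity is therefore not the source of the entropy.

\subsubsection{Higher dimensional lattices}
Let $\Delta$ be the Laplacian of $\Z^d$ and $\Phi(q)=2q+c\Delta q+K\sin q$. Conditions \textbf{C-1} and \textbf{C-2} hold, so $h\geq\log(|K|/2)$ for every $d$ and every integer $c\neq0$. In the directions $e_2,\dots,e_d$ we may add to the springs, or replace them by, forces
\[
U'(q_{x+e_j}-q_x)-U'(q_x-q_{x-e_j}),\qquad U\in\mathcal C^3(\T).
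\]
The lower bound is unchanged, however weak or strong these forces are.

\subsubsection{Chains of Froeschl\'e maps}
Take $d=1$, $m=2$ and $\Phi(q)_x=2q_x+c(\Delta q)_x+\nabla V(q_x)$, where
\[
V(u,v)=\tau_1\cos u+\tau_2\cos v+\tau_3\cos(u+v),\qquad\tau_1\tau_2\neq0 .
\]
The homogeneous solutions are the orbits of the Froeschl\'e map. After the substitution $v\mapsto-v$ the last term depends only on $u-v$, so \textbf{C-2} holds. Hence
\[
h\geq\log\frac{|\tau_1\tau_2|}4\qquad\text{for every }\tau_3\in\R .
\]
By comparison, the result of \cite{Carrasco} for one driven Froeschl\'e map takes $\tau_1,\tau_2$ large and $\tau_3$ small.

\subsection{Cocycles over the shift}
Let $d=1$, and let $\Phi$ be harmonically coupled, with symmetric derivative. By \textbf{C-1}, $\Psi$ acts on each site separately. Define $\Phi^N$ on $(\T^m)^N$ by setting $q_0=q_{N+1}=0$ in \eqref{eq.Phi}, and let
\[
f_\omega(q,q')=\big(\Phi^N(q)-q'+\omega\mathbf 1_N,\ q\big),\qquad\omega\in\T .
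\]
Here $\mathbf 1_N$ has entries $1$ at the site $N$ and $0$ elsewhere. We compose these maps with $\omega_0,\omega_1,\dots$ independent and uniform. For Lebesgue almost every initial point, the Lyapunov exponents $\chi_1\geq\dots\geq\chi_{2mN}$ exist almost surely and do not depend on $(\omega_t)$ \cite[Chapter III]{Kifer}.

\begin{proposition}\label{prop.noise}
For every $N$, Lebesgue almost every initial point and every $R>0$,
\[
\sum_{i=1}^{mN}\chi_i\geq N\kappa,\qquad \#\{i\leq mN:\chi_i\leq\log R\}\leq\frac{3mN(\rho+R)}K .
\]
\end{proposition}

The proof is in Section~\ref{ssec.noise}. Theorem~\ref{thm.noise} is the case $m=c=1$, $\Psi=0$: for its last assertion, the count vanishes whenever $R<\frac K{3N}-2$.

\section{Jacobi matrices and light rays}\label{sec.rays}

\subsection{Gram determinants}
For now $\Phi$ is any local map. The \emph{Jacobi matrix} $H$ of a solution is the derivative of the left side of \eqref{eq.field}. Its $m\times m$ blocks are
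\[
H_{(x,t),(y,s)}=\delta_{xy}(\delta_{s,t+1}+\delta_{s,t-1})\,I-\delta_{st}\,\frac{\partial\Phi_x}{\partial q_y}(q(t)).
\]
For a finite set $\Lambda\subset\Z^{d+1}$, let $H_\Lambda$ consist of the $m|\Lambda|$ rows of $H$ at the sites of $\Lambda$. Let $H[\Lambda]$ be the square submatrix with rows and columns at $\Lambda$. For $\eta\geq0$ put
\[
\Gamma_\eta(\Lambda)=\tfrac12\,\E\log\det\big(H_\Lambda H_\Lambda^{\top}+\eta^2\big).
\]
The next lemma is a Szeg\H o-type limit theorem. Compare \cite{LT}, where limits of this kind are identified with Fuglede--Kadison determinants.

\begin{lemma}\label{lem.gram}
The number $\gamma_\eta=\inf_\Lambda\Gamma_\eta(\Lambda)/|\Lambda|$ is non-negative, and $\Gamma_\eta(\Lambda_j)/|\Lambda_j|\to\gamma_\eta$ along every F\o lner sequence. Moreover, $\gamma_\eta\to\gamma_0$ as $\eta\to0$.
\end{lemma}

\begin{proof}
The matrix $H_\Lambda H_\Lambda^\top+\eta^2$ is the Gram matrix of the vectors $(H_\alpha,\eta e_\alpha)\in\ell^2\oplus\ell^2$, where $H_\alpha$ runs over the rows at $\Lambda$ and the $e_\alpha$ are orthonormal. Order $\Z^{d+1}$ lexicographically, with time first.

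For a finite set $P$ of sites preceding the origin, take the $m$ vectors at the origin and project them orthogonally to the span of the vectors at $P$. Let $g(P)$ be the mean logarithm of the volume spanned by the projections. It does not increase when $P$ grows. It is also non-negative. Indeed, the rows at the origin have an identity block in the columns at $(x,t)=(0,1)$, and all preceding rows vanish in these columns.

By Gram--Schmidt and stationarity,
\[
\Gamma_\eta(\Lambda)=\sum_{v\in\Lambda}g\big(\{w-v:\ w\in\Lambda,\ w<v\}\big)\geq|\Lambda|\inf_Pg(P).
\]
Fix $P$. Along a F\o lner sequence, all but $o(|\Lambda|)$ of the sites $v\in\Lambda$ satisfy $v+P\subset\Lambda$, and these contribute at most $g(P)$. The others contribute at most $g(\emptyset)<\infty$. So the limit exists and equals $\inf_Pg(P)=\gamma_\eta$.

Finally, $\Gamma_\eta(\Lambda)$ decreases to $\Gamma_0(\Lambda)$ as $\eta\downarrow0$. Exchanging the two infima gives $\gamma_\eta\downarrow\gamma_0$.
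\end{proof}

We write $\gamma=\gamma_0$. The link between $H$ and the derivative of the dynamics is the following identity.

\begin{lemma}\label{lem.minors}
Let $G=(G^0\,|\,G^+)$ be an $n\times(p+n)$ matrix with $\det G^+=\pm1$. Let $D$ be the $(p+n)\times p$ matrix whose first $p$ rows form the identity and which satisfies $GD=0$. For a set $S$ of $p$ indices, let $D_S$ consist of the rows of $D$ in $S$, and $G^{S^c}$ of the columns of $G$ outside $S$. Then
\[
|\det D_S|=|\det G^{S^c}|,\qquad \det(D^\top D)=\det(GG^\top).
\]
\end{lemma}

\begin{proof}
Let $\Pi_S$ be the coordinate projection to $S$. Then
\[
\begin{pmatrix}\Pi_S\\ G\end{pmatrix}\Big(D\ \Big|\ \begin{matrix}0\\ I\end{matrix}\Big)=\begin{pmatrix}D_S&*\\0&G^+\end{pmatrix}.
\]
The factors on the left have determinants $\pm\det G^{S^c}$ and $1$. This proves the first identity, and the second follows from the Cauchy--Binet formula.
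\end{proof}

\subsection{Subharmonicity along rays}
We state Herman's argument in the iterated form that we need.

\begin{lemma}\label{lem.herman}
Let $M$ be a bounded random square matrix, and assign to each index $\alpha$ an integer, called its level. Let $M_{\leq k}$ be the principal submatrix on the indices of level at most $k$. Suppose that for each level $k$ there is a measure preserving action of $\T$ on the probability space with the following property. Under the action of $\theta$, the only entries of $M_{\leq k}$ that change are the diagonal entries of level $k$, and these have the form
\[
b_\alpha+K_\alpha\cos(\varphi_\alpha+n_\alpha\theta).
\]
Here $b_\alpha,\varphi_\alpha$ do not depend on $\theta$, while $K_\alpha\in\R\setminus\{0\}$ and $n_\alpha\in\Z\setminus\{0\}$ are constants. Then
\[
\E\log|\det M|\geq\sum_\alpha\log\frac{|K_\alpha|}2 .
\]
\end{lemma}

\begin{proof}
Let $I_k$ be the set of indices of level $k$. The determinant of $M_{\leq k}$ is affine in each diagonal entry, and the coefficient of the product of the diagonal entries in $I_k$ is $\det M_{\leq k-1}$. (An empty determinant is $1$.) Along an orbit of the action, $\det M_{\leq k}$ is therefore a trigonometric polynomial in $\theta$ of degree at most $D=\sum_{I_k}|n_\alpha|$. Its coefficient of $e^{iD\theta}$ has modulus
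\[
|\det M_{\leq k-1}|\prod_{\alpha\in I_k}\frac{|K_\alpha|}2 .
\]
By Jensen's formula, the mean over $\theta$ of $\log|\det M_{\leq k}|$ is at least the logarithm of this number. All these logarithms are bounded above, so we may take expectations:
\[
\E\log|\det M_{\leq k}|\geq\E\log|\det M_{\leq k-1}|+\sum_{\alpha\in I_k}\log\frac{|K_\alpha|}2 .
\]
Induction on $k$ finishes the proof.
\end{proof}

Now let $\Phi$ be harmonically coupled. The \emph{level} of the site $(x,t)$ is $x_1+t$. Parametrize the solutions of \eqref{eq.field} by $(q(1),q(0))$, which has law $\mu$. Let $\mathcal R^k_\theta$ add $\theta$ to all the coordinates $q_y^i(1)$ with $y_1=k-1$, and leave the rest of $(q(1),q(0))$ unchanged. This is an action of $\T$ that preserves $\mu$.

\begin{lemma}\label{lem.rays}
Let $t\geq1$. If $x_1+t<k$, then $\mathcal R^k_\theta$ does not change $q_x(t)$. If $x_1+t=k$, then it adds $c^{t-1}\theta$ to each coordinate of $q_x(t)$.
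\end{lemma}

\begin{proof}
This holds for $t=1$ by definition, and $q(0)$ does not change. For $t\geq1$,
\[
q^i_x(t+1)-c\,q^i_{x+e}(t)=K_i\sin q^i_x(t)+\Psi(q(t))^i_x+c\,q^i_{x-e}(t)-q^i_x(t-1).
\]
The two sites on the left have the same level. By \textbf{C-1}, every site on the right has lower level. The claim follows by induction on $t$.
\end{proof}

In particular the angles $q_0^1(t)$, $t\geq1$, are independent and uniform, also when the kicks vanish. This is why the entropy of $F$ alone is infinite.

\begin{proposition}\label{prop.gamma}
If $\Phi$ is harmonically coupled, then $\kappa\leq\gamma\leq\kappa+m\rho/K$.
\end{proposition}

\begin{proof}
Let $\Lambda$ be finite. By stationarity we may assume that $\Lambda\subset\{t\geq1\}$. By \textbf{C-1}, the rows of $H$ at $(x,t)$ depend only on the $q_y(t)$ with $y_1=x_1$, and these sites all have the level of $(x,t)$.

By Lemma~\ref{lem.rays}, $\mathcal R_\theta^k$ does not change the rows of level less than $k$. For a row $(x,t,i)$ of level $k$, it adds the same angle $c^{t-1}\theta$ to all the variables on which the row depends. By \textbf{C-2}, the only term that changes is $-K_i\cos(q_x^i(t)+c^{t-1}\theta)$, in the diagonal entry.

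So Lemma~\ref{lem.herman} applies to $H[\Lambda]$. Together with the Cauchy--Binet formula it gives
\[
\Gamma_0(\Lambda)\geq\E\log|\det H[\Lambda]|\geq\kappa|\Lambda| .
\]
Hence $\gamma\geq\kappa$.

For the upper bound, $\gamma\leq\Gamma_0(\{0\})$. A row of $H$ has squared norm $\norm{W_\alpha}^2+2$. Apply Hadamard's inequality, and then Lemma~\ref{lem.row} with $R=0$.
\end{proof}

\subsection{One noisy end}\label{ssec.noise}

\begin{proof}[Proof of Proposition~\ref{prop.noise}]
Fix the initial point $(q(0),q(-1))$. In this proof $\E$ is the mean over the noise only.

Let $k\geq N+1$, and add $\theta$ to $\omega_{k-N-1}$. The first variable affected is $q_N(k-N)$. The induction of Lemma~\ref{lem.rays} shows that the variables of level less than $k$ do not change, and that $c^{N-x}\theta$ is added to each coordinate of $q_x(k-x)$.

Let $\Lambda=\{1,\dots,N\}\times\{N,\dots,N+T-1\}$, and let $H$ be the Jacobi matrix of the finite chain. All sites of $\Lambda$ have level at least $N+1$, so Lemma~\ref{lem.herman} gives $\E\log|\det H[\Lambda]|\geq\kappa NT$.

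Apply Lemma~\ref{lem.minors} to $G=H_\Lambda$. The first $p$ columns are those at times $N-1$ and $N$, and $S$ consists of those at times $N-1$ and $N+T$. We get
\[
|\det H[\Lambda]|=\Big|\det\frac{\partial q(N+T)}{\partial q(N)}\Big| .
\]
This is a minor of order $mN$ of the derivative of the evolution from time $N$ to time $N+T$. If $\chi_i(T)$ are the exponents of that derivative, then
\[
\E\sum_{i\leq mN}\chi_i(T)\geq N\kappa .
\]

For $(x,t)\in\Lambda$, the law of $q_x(t)$ is invariant under adding a common angle to its coordinates. So Lemmas~\ref{lem.row} and~\ref{lem.horn} give
\[
\E\sum_{i\leq mN}\phi_R(\chi_i(T))\leq N\kappa+\frac{mN(\rho+R)}K .
\]
For almost every initial point, the $\chi_i(T)$ converge boundedly and almost surely to the non-random numbers $\chi_i$. Pass to the limit in both inequalities and use \eqref{eq.count}.
\end{proof}

\section{The entropy formula}\label{sec.entropy}

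In this section $\Phi$ is an arbitrary local map.

\subsection{Cones}
Let $B\subset\Z^d$ be a cube, and let $B^j$ be the set of points at $\ell^\infty$-distance at most $rj$ from $B$. For $T\geq2$ define
\[
\Lambda=\{(x,t):0\leq t<T,\ x\in B^{T-1-t}\},\qquad \Lambda^0=B^T\times\{-1,0\},\qquad\Lambda^+=\Lambda+(0,1).
\]
Put $\bar\Lambda=\Lambda^0\cup\Lambda^+$, $n=m|\Lambda|$ and $p=m|\Lambda^0|$.

The equations \eqref{eq.field} at the sites of $\Lambda$ involve only the variables at $\bar\Lambda$. They determine successively those at $\Lambda^+$ from those at $\Lambda^0$. So the field on $\bar\Lambda$ is $Q(z)$, where $z\in\T^p$ is uniformly distributed and $Q:\T^p\to\T^{p+n}$ is a $\mathcal C^2$ graph map.

We regard $H_\Lambda$ as an $n\times(p+n)$ matrix depending on $z$. Its columns at $\Lambda^+$ form a unitriangular matrix, and $H_\Lambda\,dQ=0$. Thus Lemma~\ref{lem.minors} applies with $G=H_\Lambda$ and $D=dQ$.

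Call a sequence of cones \emph{wide} if $T\to\infty$ and the side of $B$ is at least $T^2$. Along a wide sequence, both $\Lambda$ and $\bar\Lambda$ are F\o lner, $|\Lambda|\sim|\bar\Lambda|\sim T|B|$, and $p/n\to0$. Consequently
\begin{equation}\label{eq.nu}
\nu:=\binom{n+p}{p}\quad\text{satisfies}\quad\log\nu=o(n).
\end{equation}

\subsection{Counting solutions}
Fix a cone. For each $z$, choose a set $S(z)$ of $p$ coordinates that maximizes $|\det H_\Lambda^{S^c}|$, taking the first in a fixed order in case of a tie. Put
\[
A(z)=H_\Lambda^{S(z)^c},\qquad J(z)=|\det A(z)|\geq1,
\]
and let $a_1(z),\dots,a_n(z)$ be the singular values of $A(z)$.

By the Cauchy--Binet formula, $J^2\geq\det(H_\Lambda H_\Lambda^\top)/\nu$. Also $AA^\top\leq H_\Lambda H_\Lambda^\top$. Therefore
\begin{align}
\E\log J&\geq\Gamma_0(\Lambda)-\tfrac12\log\nu,\label{eq.J}\\
\E\sum_i\log\Big(1+\frac{\eta^2}{a_i^2}\Big)&\leq2\big(\Gamma_\eta(\Lambda)-\Gamma_0(\Lambda)\big)+\log\nu .\label{eq.small}
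\end{align}
By Lemma~\ref{lem.gram}, the second inequality says that the small singular values contribute little to the determinant, uniformly along wide sequences. This is what replaces the usual estimates of Pesin theory.

\begin{definition}
A finite set $Z\subset\T^p$ is an \emph{$s$-cluster} if $S(z)$ and the coordinates of $Q(z)$ in $S(z)$ are the same for all $z\in Z$, and $Q(Z)$ has diameter at most $s$ in the $\ell^\infty$-distance.
\end{definition}

So a cluster is a set of nearby solutions of one boundary value problem. Let $b(z,s)$ be the number of indices $i$ with $a_i(z)\leq\sqrt s$.

\begin{lemma}\label{lem.split}
There is $s_0>0$, depending only on $\Phi$, with the following property. If $s\leq s_0$, $Z$ is an $s$-cluster and $z_*\in Z$, then $Z$ can be partitioned into at most
\[
s^{-b(z_*,s)}\exp(4ns^{1/4})
\]
sets, each of which is an $s^{5/4}$-cluster.
\end{lemma}

\begin{proof}
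Write $A=A(z_*)$ and $b=b(z_*,s)$. For $z\in Z$, the difference $Q(z)-Q(z_*)$ vanishes on $S(z_*)$. Its other coordinates lift to a vector $u\in[-s,s]^n$.

Both points solve the equations at $\Lambda$, and each equation involves a bounded number of variables. By Taylor's formula, each coordinate of $Au$ is within $C_0s^2$ of $2\pi\Z$, where $C_0$ depends only on $\Phi$. These coordinates are also $O(s)$. So for small $s$,
\[
\norm{Au}\leq C_0s^2\sqrt n .
\]

Let $V$ be the $b$-dimensional space spanned by the right singular vectors of $A$ with singular value at most $\sqrt s$. The component of $u$ orthogonal to $V$ has norm at most $C_0s^{3/2}\sqrt n$. The component in $V$ lies in the ball of radius $s\sqrt n$. This ball has an $s^{3/2}\sqrt n$-net with at most $(1+2s^{-1/2})^b\leq s^{-b}$ points. So we can assign to $z$ a point $w$ of the net with
\[
\norm{u-w}\leq(C_0+1)s^{3/2}\sqrt n .
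\]

Call a coordinate $\alpha$ exceptional if $|u_\alpha-w_\alpha|>\frac12s^{5/4}$. There are at most $C_1n\sqrt s$ exceptional coordinates, where $C_1=4(C_0+1)^2$. Divide $[-s,s]$ into at most $3s^{-1/4}$ intervals of length at most $s^{5/4}$. Label $z$ by the point $w$, the set of exceptional coordinates, and the intervals containing the exceptional $u_\alpha$. Points with the same label form an $s^{5/4}$-cluster.

For a given $w$, the number of labels is at most
\[
\sum_{k\leq C_1n\sqrt s}\binom nk(3s^{-1/4})^k\leq(\sqrt s)^{-C_1n\sqrt s}\,\big(1+3s^{1/4}\big)^n .
\]
This is at most $\exp(4ns^{1/4})$ once $\frac12C_1s^{1/4}\log(1/s)\leq1$.
\end{proof}

We may assume that $s_0\leq2^{-16}$.

\begin{lemma}\label{lem.kraft}
Let $s\leq s_0$ and $\eta=s^{1/4}$, and put
\[
\ell(z)=10\sum_{i=1}^n\log\Big(1+\frac{\eta^2}{a_i(z)^2}\Big)+8n\eta .
\]
Then $\sum_{z\in Z}e^{-\ell(z)}\leq1$ for every $s$-cluster $Z$.
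\end{lemma}

\begin{proof}
Let $\epsilon_j=s^{(5/4)^j}$ for $j\geq0$. Starting from $Z$, split each $\epsilon_j$-cluster into $\epsilon_{j+1}$-clusters by Lemma~\ref{lem.split}, taking for $z_*$ a point of the cluster that minimizes $b(\cdot,\epsilon_j)$. The cluster containing $z$ is then split into at most $e^{\ell_j(z)}$ parts, where
\[
\ell_j(z)=b(z,\epsilon_j)\log(1/\epsilon_j)+4n\epsilon_j^{1/4}.
\]
Since $Z$ is finite and $Q$ is injective, we reach singletons after finitely many steps. Give $Z$ mass one, and divide the mass equally among the parts at each step. The point $z$ receives at least $\exp(-\sum_j\ell_j(z))$. It remains to check that $\sum_j\ell_j\leq\ell$.

First, $\sum_j\epsilon_j^{1/4}\leq2\eta$, because consecutive terms have ratio $\epsilon_j^{1/16}\leq\frac12$. Next, a singular value $a$ is counted in $b(z,\epsilon_j)$ only if $\epsilon_j\geq a^2$, which forces $a\leq\eta^2$. The numbers $\log(1/\epsilon_j)$ grow geometrically with ratio $5/4$. So the total contribution of $a$ is at most
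\[
5\log\frac1{a^2}=10\log\frac1a\leq10\log\Big(1+\frac{\eta^2}{a^2}\Big).\qedhere
\]
\end{proof}

\subsection{The lower bound for the entropy}

\begin{proposition}\label{prop.lower}
For every local map, $h\geq\gamma$.
\end{proposition}

\begin{proof}
Divide $\T$ into equal arcs of length $s\leq s_0$. Let $\xi$ be the partition of $X\times X$ according to the arcs containing the coordinates of $q_0(0)$. Fix a cone, and regard an atom $C$ of $\xi^{\bar\Lambda}$ as a subset of $\T^p$. Then $Q(C)$ has diameter at most $s$.

For a set $S$ of $p$ coordinates, let $Q_S:\T^p\to\T^p$ be the corresponding part of $Q$. By Lemma~\ref{lem.minors}, its Jacobian on $\{S(z)=S\}$ is $J$. With normalized Lebesgue measure on both tori, the area formula gives
\[
\int_{C\cap\{S(z)=S\}}Je^{-\ell}\,dz=\int_{\T^p}\ \sum_{\substack{z\in C,\ S(z)=S\\ Q_S(z)=y}}e^{-\ell(z)}\ dy .
\]
Any finite set of points $z$ appearing in the inner sum is an $s$-cluster. So the sum is at most $1$, by Lemma~\ref{lem.kraft}. Adding over $S$ we obtain $\int_CJe^{-\ell}\,dz\leq\nu$. By Jensen's inequality,
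\[
\E[\log J-\ell\mid C]\leq\log\nu-\log\Prob(C).
\]
Average over $C$ and use \eqref{eq.J} and \eqref{eq.small}:
\[
\Ent(\xi^{\bar\Lambda})\geq\E\log J-\E\ell-\log\nu\geq\Gamma_0(\Lambda)-20\big(\Gamma_\eta(\Lambda)-\Gamma_0(\Lambda)\big)-8n\eta-12\log\nu .
\]
Divide by $|\Lambda|$ and pass to the limit along a wide sequence. By Lemma~\ref{lem.gram} and \eqref{eq.nu},
\[
h\geq h(\xi)\geq\gamma-20(\gamma_\eta-\gamma)-8m\eta .
\]
Now let $s\to0$. Then $\eta\to0$, and $\gamma_\eta\to\gamma$ by Lemma~\ref{lem.gram}.
\end{proof}

\subsection{The upper bound for the entropy}
The first inequality below is Ruelle's \cite{Ruelle78}, with attention to its dependence on the dimension.

\begin{proposition}\label{prop.upper}
The limits \eqref{eq.Sigma} exist, and the sequence $T\Sigma_T$ is subadditive. Moreover, $h\leq\Sigma_T+6m/T$ for all $T\geq2$, and $\limsup_T\Sigma_T\leq\gamma$.
\end{proposition}

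\begin{proof}
For a matrix $M$, write $\mathcal S(M)=\sum_i(\log\sigma_i(M))^+$.

\smallskip\noindent\emph{Existence.}
Fix $T$ and let $M=dF_L^T$. Its entries are bounded local functions, and they vanish between sites at distance greater than $rT$. So $\norm M$ is bounded independently of $L$. For each $k$, the number $L^{-d}\,\E\operatorname{tr}(MM^\top)^k$ does not depend on $L$ once $L$ is large. Polynomial approximation of $\lambda\mapsto\frac12(\log\lambda)^+$ shows that \eqref{eq.Sigma} exists. Subadditivity follows from $\mathcal S(M)=\max_{k\geq0}\log\norm{\wedge^kM}$ and the invariance of Lebesgue measure.

Now let $T\geq2$, consider a cone, and put $n'=2m|B|$. Let $g:\T^p\to\T^{n'}$ be the part of $Q$ that gives $(q_x(T),q_x(T-1))_{x\in B}$. If $L$ is the side of $B^T$, then $dg$ is obtained from $dF_L^T$ by deleting $O(L^{d-1})$ rows. By the interlacing of singular values,
\begin{equation}\label{eq.window}
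\frac{\E\,\mathcal S(dg)}{|B|}\longrightarrow T\Sigma_T\qquad\text{as }|B|\to\infty,\ \text{for fixed }T.
\end{equation}

\smallskip\noindent\emph{Comparison with $\gamma$.}
The rows of $dQ$ include those of the identity and those of $dg$, in disjoint positions. Hence $dQ^\top dQ\geq I+dg^\top dg$, and Lemma~\ref{lem.minors} gives $\E\,\mathcal S(dg)\leq\Gamma_0(\Lambda)$. For each $T$, choose $B$ of side at least $T^2$, so large that the quotient in \eqref{eq.window} is at least $T\Sigma_T-1$. These cones form a wide sequence. By Lemma~\ref{lem.gram}, $\limsup_T\Sigma_T\leq\gamma$.

\smallskip\noindent\emph{Comparison with $h$.}
Fix $T$. Let $\zeta$ be the partition of $X\times X$ according to the cube of side $s=2\pi/2^k$ containing $(q_0(0),q_0(-1))$, and write $\zeta^B$ for the join of its spatial translates by $B$. Let $h_T(\zeta)$ be the entropy of $\zeta$ for the action of $\Z^d\times T\Z$. Then $h_T(\zeta)\to Th$ as $k\to\infty$. By the chain rule,
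\begin{equation}\label{eq.chain}
|B|\,h_T(\zeta)\leq\Ent(F^{-T}\zeta^B\mid\zeta^B)\leq\Ent(F^{-T}\zeta^B\mid\zeta^{B^T})+|B^T\setminus B|\,\Ent(\zeta).
\end{equation}

An atom of $\zeta^{B^T}$ is a cube $C\subset\T^p$ of side $s$. We count the cubes of side $s$ in $\T^{n'}$ that meet $g(C)$, working with lifts. Each coordinate of $g$ depends on a number of variables bounded in terms of $T$, and its second derivatives are bounded in terms of $T$. So, if $s$ is small depending on $T$ but not on $B$, then for any $z\in C$ all these cubes lie in
\[
g(z)+d_zg\big([-s,s]^p\big)+[-2s,2s]^{n'} .
\]
Take $B$ so large that $p\leq4n'$. This set is then contained in an ellipsoid with semi-axes $4s\sqrt{n'}\max(\sigma_i(d_zg),1)$. The unit ball of $\R^{n'}$ has volume at most $(2\pi e/n')^{n'/2}$, and $4\sqrt{2\pi e}<e^3$. So the number of cubes is at most $\exp(3n'+\mathcal S(d_zg))$. Therefore
\[
\Ent(F^{-T}\zeta^B\mid\zeta^{B^T})\leq6m|B|+\E\,\mathcal S(dg).
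\]
Insert this in \eqref{eq.chain}, divide by $|B|$, and let first $|B|\to\infty$ and then $k\to\infty$. By \eqref{eq.window} we get $Th\leq6m+T\Sigma_T$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Propositions~\ref{prop.lower} and~\ref{prop.upper} give
\[
\gamma\leq h\leq\liminf_T\Sigma_T\leq\limsup_T\Sigma_T\leq\gamma .
\]
By subadditivity, the limit of $\Sigma_T$ is also its infimum. This proves (a). Since $h=\gamma$, part (b) is Proposition~\ref{prop.gamma}.
\end{proof}

\end{document}
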